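# A geometric characterization of the zero sets of Bergman spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a sequence to be the zero set of a function in the Bergman space $A^p_\alpha$, for all $0<p<\infty$ and $\alpha>-1$. It is Korenblum's inequality between partial Blaschke sums and entropy, averaged over an explicit class of random dyadic partitions of the circle. It involves no auxiliary analytic or harmonic function, and it determines the least norm of a function with prescribed zeros up to a constant factor. We also characterize the critical sets of Blaschke products and find the exact condition for a sequence with random arguments to be a Bergman zero set.

## 1. Introduction

The space $A^p_\alpha$ consists of the holomorphic functions on the unit disc $\mathbb D$ with $\int|f|^p(1-|z|^2)^\alpha\,dA<\infty$, where $dA$ is normalized area. Throughout, $\Lambda$ is a sequence in $\mathbb D\setminus\{0\}$, with repetitions allowed and no limit point in $\mathbb D$. It is a *zero set* if some function in the space has exactly these zeros.

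### Previous results

Horowitz [Ho] showed that the zero sets depend on $p$ and are not closed under unions. The best geometric results are due to Korenblum [Ko] and Seip [S1, S2]; see [HKZ, Ch. 4]. For a finite subset $E$ of the circle, they compare the Blaschke sum $\Sigma(\Lambda,E)$ over the Stolz star of $E$ with the entropy $\kappa(E)=\sum|I|\log(1/|I|)$ of the complementary arcs.

- For $A^p_\alpha$, the condition $\limsup_{\kappa\to\infty}\Sigma/\kappa<(1+\alpha)/p$ is sufficient, and the same condition with $\le$ is necessary.
- For the growth space $A^{-\beta}=\{f:\sup(1-|z|)^\beta|f(z)|<\infty\}$, Seip's necessary condition and his sufficient condition differ by a term of order $\log\kappa(E)$.

The known exact criteria are potential-theoretic. Luecking's criterion for $A^p_\alpha$ [Lu], extended in [KR], asks for the existence of a suitable harmonic function. Khabibullin's criterion for $A^{-\beta}$ [Kh] tests $\Lambda$ against Green functions of subdomains. For the Fock space, Hou and Ma [HM] recently gave a variational criterion using logarithmic potentials and relative entropy. A geometric characterization of Bergman zero sets has remained open; see [HKZ, p. 133], [Kr, §1] and [LLZ].

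### The criterion

Put $\mathbb T=\mathbb R/\mathbb Z$ and identify $e^{2\pi i(x+iy)}\in\mathbb D$ with $(x,y)\in\mathbb T\times(0,\infty)$. Let $\mathcal D_n$ be the set of half-open dyadic arcs of length $2^{-n}$, and let $\mathcal D=\bigcup_{n\ge0}\mathcal D_n$. For $I\in\mathcal D$, let $3I$ be the union of $I$ and its neighbours of the same length. The Carleson box over $I$ is $Q_I=I\times(0,|I|]$.

**Definition.** A *fractional partition* is a finitely supported family $\sigma=(\sigma_I)_{I\in\mathcal D}$ of nonnegative numbers with $\sum_I\sigma_I\mathbf 1_I\equiv1$. It is *$\Gamma$-regular* if

$$\sum_{J\in\mathcal D_k,\ J\subset3I}\sigma_J|J|^2\le\Gamma\,\sigma_I|I|^2\qquad\text{for all }I\in\mathcal D_n,\ k\ge n\ge 0.\tag{1}$$

Put

$$\varphi_\sigma=1-\sum_I\sigma_I\mathbf 1_{Q_I},\qquad S(\Lambda,\sigma)=\sum_{\lambda\in\Lambda}\varphi_\sigma(\lambda)\log\frac1{|\lambda|}.$$

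Then $0\le\varphi_\sigma\le1$, and the last sum has finitely many nonzero terms. Fix any $\Gamma\ge1000$. "Regular" will mean $\Gamma$-regular.

**Theorem 1.** *Let $0<p<\infty$ and $\alpha>-1$. Then $\Lambda$ is a zero set for $A^p_\alpha$ if and only if there is a constant $C_\Lambda$ such that, for every regular fractional partition $\sigma$,*

$$p\,S(\Lambda,\sigma)\le\sum_I\sigma_I|I|\log\frac{\sigma_I}{|I|^{1+\alpha}}+C_\Lambda.\tag{2}$$

If every $\sigma_I$ is $0$ or $1$, then $\sigma$ is a partition and (2) is Korenblum's inequality $p\Sigma\le(1+\alpha)\kappa+C$ for a dyadic star. In general, $\sigma_I$ is the probability that $I$ belongs to a random partition: choose $t$ uniformly in $(0,1]$ and take the maximal arcs $I$ with $\sum_{J\supset I}\sigma_J\ge t$. Thus (2) is the average of Korenblum's inequality, corrected by the Shannon term $\sum\sigma_I|I|\log\sigma_I$. The restriction (1) makes the condition exact.

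We prove a quantitative version for nonradial weights. Let $T_I=I\times(|I|/2,|I|]$, with the central disc $\{|z|<e^{-2\pi}\}$ added to $T_{\mathbb T}$. These sets partition $\mathbb D$. Make $\mathcal D$ a graph by joining each arc to its parent, its children and its neighbours, and let $d$ be the graph distance.

For $L\ge1$, an *$L$-weight* is a positive measurable function $\omega$ with $\omega(z)\le e^L\omega(z')$ whenever $z\in T_I$, $z'\in T_J$ and $d(I,J)\le1$. Write

$$\nu_I=\sigma_I|I|,\qquad\omega_I=\int_{T_I}\omega\,dA,\qquad H_\omega(\sigma)=\sum_I\nu_I\log\frac{\nu_I}{\omega_I}.$$

Note that $\sum\nu_I=1$.

**Theorem 2.** *Let $\omega$ be an $L$-weight, $0<p<\infty$, and $\Lambda\subset\{|z|\ge e^{-2\pi}\}$. Put*

$$\mathcal M=\inf\Big\{\int|f|^p\omega\,dA:\ f(0)=1,\ f\text{ has zero set }\Lambda\Big\},$$

$$\mathcal K=\sup_{\sigma\ \mathrm{regular}}\big(pS(\Lambda,\sigma)-H_\omega(\sigma)\big).$$

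*Then, with an absolute constant $C$ and with infinite values allowed,*

$$\mathcal K-CL\log\Gamma\le\log\mathcal M\le\mathcal K+CL.$$

Theorem 1 follows, since $\omega=(1-|z|^2)^\alpha$ is an $L$-weight for some $L$, with $\omega_I\asymp|I|^{2+\alpha}$, and finitely many points affect neither side of the equivalence.

Regularity cannot be dropped from Theorem 2. For this weight and the zeros of $1-e^{2\pi m}z^m$, we have $\log\mathcal M\le2\pi pm-(1+\alpha)\log m+O(1)$. But the partition into two halves gives $pS-H_\omega=2\pi pm+O(1)$.

### Method

The starting point is Khabibullin's idea [Kh]. One dualizes the existence problem to inequalities for potentials of representing (Arens–Singer) measures. One then majorizes those potentials by simpler test functions, at a cost that depends on the weight but not on the zeros. For an integral norm the cost is a relative entropy. Section 3 shows that the simpler test functions can be taken to be $\varphi_\sigma(z)\log(1/|z|)$. These are not subharmonic, and Section 4 shows that under (1) they still satisfy a Jensen inequality. Section 5 gives the applications.

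## 2. Preliminaries

In Sections 2–4, $C$ denotes absolute constants. We use Gibbs' inequality: for a probability vector $(\nu_i)$ and positive numbers $q_i$,

$$\sum\nu_i\log q_i\le\sum\nu_i\log\nu_i+\log\sum q_i.\tag{3}$$

The graph $\mathcal D$ has degree at most $5$, so

$$\sum_J6^{-d(I,J)}\le6.\tag{4}$$

For an $L$-weight, $I\mapsto\log\omega_I$ is $CL$-Lipschitz on $\mathcal D$.

We lift functions and measures on $\mathbb D$ to $1$-periodic ones on the upper half-plane $\mathbb H$. Arcs lift to dyadic intervals of length at most $1$, denoted by the same letters. For such an interval $I$ with centre $x_I$, and for $z=x+iy\in\mathbb H$, put

$$z_I=x_I-i|I|,\qquad\rho_I(z)=\log\frac{|z-z_I|^2}{y|I|}\ge\log4.$$

Then

$$d(I,J)\le C\rho_I(z)\qquad\text{if }e^{2\pi iz}\in T_J.\tag{5}$$

To see this, pass from $I$ and $J$ to their ancestors of the least dyadic length $\ge\min(1,|z-z_I|)$. These ancestors are equal or adjacent.

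## 3. Sufficiency

A *representing measure* is a compactly supported probability measure $\tau$ on $\mathbb D$ with $\int h\,d\tau=h(0)$ for every harmonic $h$ on $\mathbb D$. Its potential is $V_\tau(\lambda)=\int\log|1-\zeta/\lambda|\,d\tau(\zeta)$.

**Proposition 3.** *Let $\omega$ be an $L$-weight, and let $d\tau=g\omega\,dA$ be a representing measure supported in $|z|\le r<1$. There is a $1000$-regular $\sigma$ such that*

$$V_\tau(\lambda)\le\varphi_\sigma(\lambda)\log\frac1{|\lambda|}\quad(0<|\lambda|\le r),\qquad H_\omega(\sigma)\le\int\log g\,d\tau+CL.$$

*Proof.* **Construction.** Let $\tilde\tau$ be the periodic lift of $\tau$, and write $w=u+it\in\mathbb H$. The Poisson kernel of $\mathbb H$ periodizes to that of $\mathbb D$, so

$$\int\frac{t}{\pi|x-w|^2}\,d\tilde\tau(w)=1\qquad(x\in\mathbb R).\tag{6}$$

Choose $n\ge1$ with $100\cdot2^{-n}\le\frac1{2\pi}\log\frac1r$. For dyadic intervals $I$, put $D_I(w)=|x_I-w|+2|I|$ and

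$$F_I(w)=D_I(w)^{-2}\quad(2^{-n}<|I|\le1),\qquad F_I(w)=\frac1{|I|}\int_I\frac{dx}{|x-w|^2}\quad(|I|=2^{-n}).$$

Let $\hat I$ be the parent of $I$, with the convention $F_{\hat I}=0$ when $|I|=1$. Define

$$\sigma_I=\int\frac t\pi\,(F_I-F_{\hat I})\,d\tilde\tau\qquad(2^{-n}\le|I|\le1),$$

and $\sigma_I=0$ for shorter arcs. This does not depend on the lift of $I$. We claim that on the support of $\tilde\tau$,

$$|I|D_I^{-3}\le F_I-F_{\hat I}\le11\,|I|D_I^{-3},\tag{7}$$

where the upper bound is asserted only for $|I|<1$.

Write $\ell=|I|$ and $D=D_I\ge2\ell$. The case $\ell=1$ is clear. Otherwise $\frac32\ell\le D_{\hat I}-D\le\frac52\ell$ and $F_I\ge D^{-2}$, so

$$F_I-F_{\hat I}\ge D^{-2}-(D+\tfrac32\ell)^{-2}\ge\ell D^{-3}.$$

If $\ell>2^{-n}$, the difference is at most $5\ell D^{-3}$. If $\ell=2^{-n}$, then $D\ge100\ell$, and the difference is at most $(D-\frac52\ell)^{-2}-(D+\frac52\ell)^{-2}\le11\ell D^{-3}$. This proves (7).

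In particular $\sigma_I\ge0$. Telescoping and (6) show that $\sigma$ is a fractional partition.

**Regularity.** Let $|I|=\ell$, and let $J$ run over the dyadic intervals of a fixed length $h\le\ell$ in $3I$. Then

$$\sum_J(h/D_J)^3\le90\,(\ell/D_I)^3.$$

Indeed, if $|x_I-w|\ge4\ell$, there are $3\ell/h$ terms, each with $D_J\ge\frac5{12}D_I$. Otherwise $D_I<6\ell$, and the sum is at most $2\sum_{j\ge2}j^{-3}<90/216$.

Multiply by $t/\pi$, integrate, and use (7). This gives (1) with constant $990$ for $1\le k\le n$. The other cases are trivial.

**The potential.** Let $\lambda=e^{2\pi iz}$ with $z=x+iy$. The function $\log|1-\bar\lambda\zeta|$ is harmonic in $\zeta$, and the Green function of $\mathbb H$ periodizes to that of $\mathbb D$. Hence

$$V_\tau(\lambda)=2\pi y-\int\log\Big|\frac{z-\bar w}{z-w}\Big|\,d\tilde\tau\le2\pi y\Big(1-\int\frac{t}{\pi|z-\bar w|^2}\,d\tilde\tau\Big).$$

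Here we used $|z-w|^2=|z-\bar w|^2-4yt$ and $-\log(1-a)\ge a$.

If $y>1$, then $\varphi_\sigma(\lambda)=1$ and we are done. Otherwise let $I$ be the smallest dyadic interval with $z\in Q_I$. Since $|\lambda|\le r$, we have $|I|>2^{-n}$. Also $|z-\bar w|\le D_I(w)$. So the last integral is at least

$$\int\frac t\pi F_I\,d\tilde\tau=\sum_{J\supset I}\sigma_J=1-\varphi_\sigma(\lambda).$$

**The entropy.** Put $k(w,I)=\frac t\pi|I|(F_I-F_{\hat I})$. By telescoping, $\sum_Ik(w,I)=1$, where the sum is over all dyadic intervals with $2^{-n}\le|I|\le1$.

Choose a point according to $\tau$. Let $T_J$ contain it and let $w$ be a lift of it. Then choose $I$ with probability $k(w,I)$ and project it to $\mathbb T$. By periodicity, the joint law $P(I,J)$ has marginals $\nu_I$ and $\tau_J:=\tau(T_J)$.

We claim that $\mathbb E\,d(I,J)\le C$. Condition on $w$. By (5), $d(I,J)\le CD_I(t|I|)^{-1/2}$. By (7), the intervals of length $\ell<1$ therefore contribute at most

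$$C\sum_{|I|=\ell}t^{1/2}\ell^{3/2}D_I^{-2}\le C\frac{(t\ell)^{1/2}}{t+\ell}.$$

The sum of this over dyadic $\ell$ is bounded. The intervals of length $1$ contribute at most $C\frac t{1+t}\log(2+1/t)\le C$. This proves the claim.

Apply (3) to $P$ with $q(I,J)=\nu_I6^{-d(I,J)}$. Using (4), the claim, and $P(I,J)\le\tau_J$, we obtain

$$\sum\nu_I\log\nu_I\le\sum P\log P+C\le\sum\tau_J\log\tau_J+C.$$

The claim also gives $|\sum\nu_I\log\omega_I-\sum\tau_J\log\omega_J|\le CL$. By Jensen's inequality on each $T_J$,

$$H_\omega(\sigma)\le\sum\tau_J\log\frac{\tau_J}{\omega_J}+CL\le\int\log g\,d\tau+CL.\qquad\square$$

*Proof of the upper bound in Theorem 2.* Assume $\mathcal K<\infty$. As in Hedenmalm's work [He], and in [HM], an extremal function supplies the dual measure.

Fix $r<1$ and put $\Pi(z)=\prod_{|\lambda|<r}(1-z/\lambda)$. Minimize $\int_{|z|<r}|\Pi e^\psi|^p\omega\,dA$ over holomorphic $\psi$ on $|z|<r$ with $\psi(0)=0$. By the theorems of Montel and Hurwitz and Fatou's lemma, the minimum $M_r$ is attained by some $f_r=\Pi e^\psi$. Put

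$$g=M_r^{-1}|f_r|^p\mathbf 1_{\{|z|<r\}},\qquad d\tau=g\omega\,dA.$$

The variations $\psi+cz^k$, $c\in\mathbb C$, give $\int z^k\,d\tau=0$ for $k\ge1$. So $\tau$ is a representing measure.

Put $X=p\operatorname{Re}\psi$. The competitor $(1-\varepsilon)\psi$ gives $\int\varepsilon^{-1}(e^{-\varepsilon X}-1)\,d\tau\ge0$. The integrand is integrable for $\varepsilon=1$ and decreases to $-X$ as $\varepsilon\downarrow0$. Hence $X$ is integrable and $\int X\,d\tau\le0$. By Proposition 3,

$$\log M_r=p\sum_{|\lambda|<r}V_\tau(\lambda)+\int X\,d\tau-\int\log g\,d\tau\le\mathcal K+CL.$$

As $r\to1$, a subsequence of $f_r$ converges locally uniformly to some $f$ with $f(0)=1$. By Hurwitz's theorem its zero set is exactly $\Lambda$. By Fatou's lemma, $\log\int|f|^p\omega\,dA\le\mathcal K+CL$. $\square$

## 4. Necessity

For subharmonic $s$, put $S(s,\sigma)=\int\varphi_\sigma(z)\log\frac1{|z|}\,\frac{\Delta s}{2\pi}$. If $f$ has zero set $\Lambda$, then $S(\log|f|,\sigma)=S(\Lambda,\sigma)$.

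**Proposition 4.** *Let $\Omega:\mathcal D\to\mathbb R$ be $L$-Lipschitz. Let $s$ be subharmonic in $\mathbb D$ and harmonic in $|z|<e^{-2\pi}$, with $s\le\Omega_I$ on each $T_I$. Then, for every $\Gamma\ge1$ and every $\Gamma$-regular $\sigma$,*

$$s(0)+S(s,\sigma)\le\sum_I\nu_I\Omega_I+CL\log(2\Gamma).$$

### 4.1. Reduction

Let $\sigma$ be supported on arcs of length at least $2^{-n}$. We only use such arcs. Write $s_0=s(0)$ and lift $s$ to $\mathbb H$. Divide $s$ and $\Omega$ by $CL$. By (5), we may then assume that $\Omega$ is $1$-Lipschitz and that $s\le\Omega_I+\frac12\rho_I$ on $\mathbb H$.

For $0<\delta<2^{-n}$ we have $\rho_I(z+i\delta)\le\rho_I(z)+\log4\le2\rho_I(z)$. The function $\varphi_\sigma$ is nondecreasing and left-continuous in $y$, so $S(s(\cdot+i\delta),\sigma)\uparrow S(s,\sigma)$ as $\delta\downarrow0$. We may therefore assume that $s$ is subharmonic near $\overline{\mathbb H}$ and that

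$$U_I:=\Omega_I+\rho_I-s\ge0\quad\text{on }\mathbb H.$$

Let $\mu_I$ be the signed measure equal to $y\Delta s$ on $\mathbb H$ and to $(\Omega_I-s)\,dx$ on $\mathbb R$. It is nonnegative on $\mathbb H$ and vanishes for $y>1$. Put

$$w_I=\frac{\mu_I(I\times[0,|I|])}{|I|}.$$

Jensen's formula $s_0=\int_0^1s\,dx-\int_{[0,1)\times(0,1]}y\Delta s$ gives

$$\sum\nu_Iw_I=\sum\nu_I\Omega_I-s_0-S(s,\sigma).\tag{8}$$

We must show that the left side is at least $-C\log(2\Gamma)$.

The function $k_I(z)=\frac4\pi|I|^2|z-z_I|^{-4}$ is a probability density on $\mathbb H$. Put

$$a_I=\int_{\mathbb H}U_Ik_I\,dx\,dy\in[0,\infty),\qquad b_I=\log(2+a_I).$$

We use Green's formula in the form

$$\int_{\overline{\mathbb H}}\frac Ry\,d\mu_I=\int_{\mathbb H}(s-\Omega_I)\,\Delta R.\tag{9}$$

Here $R$ vanishes on $\mathbb R$, and $R/y$ means $\partial_yR$ there. We need (9) for two functions.

- The first is Lipschitz, piecewise smooth and compactly supported. For it, (9) follows by integration by parts and decreasing smooth approximation of $s$.
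- The second is smooth, with $R=O(|z|^{-1})$ and $\nabla R=O(|z|^{-2})$. For it, cut off at radius $N$ and let $N\to\infty$, using $\int_{\mathbb H\cap\{|z|<N\}}|s|=O(N^2)$.

### 4.2. Three lemmas

**Lemma 5.** *For every interval $K\subset I$, we have $\mu_I(K\times[0,|I|])\ge-C_1|I|b_I$. In particular, $w_I\ge-C_1b_I$.*

*Proof.* The statement is scale invariant and the proof does not use periodicity, so take $|I|=1$. Let $x_1<x_2$ be the endpoints of $K$, and put $\eta=1/(2+a_I)$. Define $h(x)=\eta(x-x_1)^2(x_2-x)^2$ on $K$ and $h=0$ elsewhere.

Fix a smooth $\theta$ with $0\le\theta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put

$$R=\theta(y)\min(y,h(x)).$$

Then $R/y\le\mathbf 1_{K\times[0,1]}$, with equality almost everywhere on $\mathbb R$.

In $\mathbb H$, the distribution $\Delta R$ has two parts. One is the measure $-(1+h'^2)\,dx$ on the graph of $h$ over $K$. The other is a function supported in $Q_I$ and bounded by $C\eta$. Since $|h'|\le1$, $s-\Omega_I\le\rho_I$ and $|s-\Omega_I|\le U_I+\rho_I$, formula (9) gives

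$$\mu_I(K\times[0,1])\ge-2\int_K\rho_I(x+ih(x))\,dx-C\eta\int_{Q_I}(U_I+\rho_I).$$

The first integral is at most $C+\log(1/\eta)$. The second is at most $C(1+a_I)$, because $k_I$ is bounded below on $Q_I$. $\square$

Put $u_J=w_J^++b_J\ge\log2$. Let $E_J$ be the sum of $u_{J'}$ over the at most three arcs $J'\subset3J$ with $|J'|=|J|$.

**Lemma 6.** *We have $\displaystyle 2+a_I\le C\sum_{J\supset I}\frac{|I|}{|J|}E_J$.*

*Proof.* Write $\ell=|I|$ and take $R=\ell y/(\pi|z-z_I|^2)$. Then $\Delta R=-k_I$. Since $\int\rho_Ik_I$ is an absolute constant, (9) gives

$$a_I=C+\int\frac{\ell}{\pi|z-z_I|^2}\,d\mu_I.$$

Put $B_r=(x_I-r,x_I+r)\times[0,r)$ and $c(r)=\frac{2\ell r}{\pi(\ell^2+r^2)^2}$. Then

$$\frac\ell{\pi|z-z_I|^2}\le\frac{\ell}{\pi\big(\ell^2+\max(|x-x_I|,y)^2\big)}=\int_0^\infty c(r)\mathbf 1_{B_r}(z)\,dr,$$

with equality on $\mathbb R$. Hence

$$a_I\le C+\int_0^\infty c(r)\mu_I(B_r)\,dr.\tag{10}$$

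If $K$ is a subinterval of a dyadic interval $J'$, apply Lemma 5 to the components of $J'\setminus K$. This gives

$$\mu_{J'}(K\times[0,|J'|])\le C|J'|u_{J'}.\tag{11}$$

Let $J\supset I$ and $r\le|J|$. Raising the height of $B_r$ to $|J|$ can only increase its measure. Split the resulting rectangle over $J$ and its two neighbours. Using (11) and $\mu_I-\mu_{J'}=(\Omega_I-\Omega_{J'})\,dx$, we get

$$\mu_I(B_r)\le C|J|\big(E_J+d(I,J)\big).$$

For $r>1$, splitting over unit intervals gives in the same way $\mu_I(B_r)\le Cr(E_{\mathbb T}+d(I,\mathbb T))$.

Insert these bounds in (10), using for each $r\le1$ the smallest admissible $J$. The result is

$$a_I\le C+C\sum_{J\supset I}\frac{|I|}{|J|}\big(E_J+d(I,J)\big).$$

The terms containing $d(I,J)$ have bounded sum. Constants are absorbed because $E_I\ge\log2$. $\square$

Condition (1) controls one generation at a time. The next lemma lets us sum over generations at bounded cost. For $2^{-k}\le|J|$, put

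$$m_{J,k}=\sum_{I\in\mathcal D_k,\ I\subset J}\sigma_I|I|^2.$$

**Lemma 7.** *For every fractional partition there are integers $j_I\ge0$ such that*

$$\sum_I\nu_Ij_I\le4,\qquad\sum_{I\subset J}2^{-j_I}\sigma_I|I|^2\le4\max_km_{J,k}\quad(J\in\mathcal D).$$

*Proof.* Put $j_I=0$ if $\sigma_I=0$. For $I\in\mathcal D_k$ with $\sigma_I>0$, let $j_I$ be the largest $j\ge0$ such that $m_{J,k}\le2m_{J,k+j}$ for some $J\supset I$. It exists because $j=0$ qualifies and $\sigma$ has finite support.

Fix $k$ and $j$. The arcs $I\in\mathcal D_k$ with $\sigma_I>0$ and $j_I=j$ are covered by the maximal arcs $J$ with $|J|\ge2^{-k}$ and $m_{J,k}\le2m_{J,k+j}$. These $J$ are disjoint, so

$$\sum_{I\in\mathcal D_k,\ j_I=j}\nu_I\le2^{k+1}m_{\mathbb T,k+j}=2^{1-j}\sum_{I\in\mathcal D_{k+j}}\nu_I.$$

Summing over $k$ and $j$ gives $\sum\nu_Ij_I\le\sum_jj2^{1-j}=4$.

Now fix $J$ and let $m=\max_km_{J,k}$. For $i\ge0$, consider the group of those $k$ with $2^{-i-1}m<m_{J,k}\le2^{-i}m$. If it is nonempty, let $k_i$ be its largest member. Each $k$ in the group satisfies $m_{J,k}\le2m_{J,k_i}$. Hence $j_I\ge k_i-k$ whenever $I\in\mathcal D_k$, $I\subset J$ and $\sigma_I>0$. The group therefore contributes at most $2\cdot2^{-i}m$. Sum over $i$. $\square$

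### 4.3. Proof of Proposition 4

Put $W^\pm=\sum\nu_Iw_I^\pm$ and $Z=\sum\nu_Ib_I$. Lemma 5 gives $W^-\le C_1Z$.

If $J'$ occurs in $E_J$, then $J\subset3J'$, and (1) gives $\max_km_{J,k}\le\Gamma\sigma_{J'}|J'|^2$. By Lemmas 6 and 7,

$$\sum_I\nu_I2^{-j_I}(2+a_I)\le C\sum_J\frac{E_J}{|J|}\max_km_{J,k}\le C_2\Gamma\sum_{J'}\nu_{J'}u_{J'}=C_2\Gamma\,(W^++Z).$$

Let $\varepsilon=1/(C_2\Gamma(1+C_1))$. Apply the inequality $\log a\le\log(1/\eta)+\eta a$ with $a=2+a_I$ and $\eta=\varepsilon2^{-j_I}$, and sum against $\nu_I$:

$$Z\le\log\frac1\varepsilon+4+\frac{W^++Z}{1+C_1}.$$

Thus $W^-\le C_1Z\le W^++C\log(2\Gamma)$. By (8), this proves the proposition. $\square$

### 4.4. The lower bound in Theorem 2

**Lemma 8.** *Let $\omega$ be an $L$-weight, and let $s$ be subharmonic with $M=\int e^s\omega\,dA\in(0,\infty)$. There is a $CL$-Lipschitz function $\Omega$ on $\mathcal D$ with $s\le\Omega_I$ on $T_I$ and $\sum e^{\Omega_I}\omega_I\le e^{CL}M$.*

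*Proof.* Put $c_I=\sup_{T_I}e^s$. Apply the sub-mean value inequality to $e^s$ on discs whose radius is a small absolute multiple of $|I|$. It gives

$$c_I\omega_I\le e^{CL}\sum_{d(I,J)\le2}\int_{T_J}e^s\omega\,dA.$$

Hence $\sum c_I\omega_I\le e^{CL}M$. Put $q_I=\sum_J6^{-d(I,J)}c_J\omega_J$ and $\Omega_I=\log(q_I/\omega_I)$. Then $q_I\ge c_I\omega_I$, and $\log q_I$ is $(\log6)$-Lipschitz. The bound on $\sum q_I$ follows from (4). $\square$

Let $f$ have zero set $\Lambda$, with $f(0)=1$ and $M=\int|f|^p\omega\,dA<\infty$. Apply Lemma 8 and Proposition 4 to $s=p\log|f|$, and then apply (3) with $q_I=e^{\Omega_I}\omega_I$. For every regular $\sigma$,

$$pS(\Lambda,\sigma)\le\sum\nu_I\Omega_I+CL\log\Gamma\le H_\omega(\sigma)+\log M+CL\log\Gamma.$$

This completes the proof of Theorems 1 and 2. $\square$

## 5. Consequences

In the proofs below we discard the finitely many points with $|\lambda|<e^{-2\pi}$. The first result removes the logarithmic gap for the growth spaces.

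**Corollary 9.** *Let $\beta\ge0$. Then $\Lambda$ is a zero set for $A^{-\beta}$ if and only if, uniformly over regular $\sigma$,*

$$S(\Lambda,\sigma)\le\beta\sum_I\sigma_I|I|\log\frac1{|I|}+O(1).$$

*Proof.* Necessity is Proposition 4 with $\Omega_I=\beta\log(1/|I|)+\text{const}$.

For sufficiency, let $v=|I|^\beta$ on $T_I$, and let $p\ge1$. Then $v^p$ is a $p(1+\beta)$-weight. By (3), $H_{v^p}(\sigma)\ge p\beta\sum\nu_I\log(1/|I|)$. Theorem 2 gives functions $f_p$ with zero set $\Lambda$, with $f_p(0)=1$, and with $\|f_pv\|_{L^p(dA)}$ bounded independently of $p$. Take a locally uniform limit $f$ along a sequence $p\to\infty$. It has zero set $\Lambda$, and $\|fv\|_{L^q}$ is bounded independently of $q$. Hence $fv$ is bounded. $\square$

Kraus [Kr, Theorem 1.1] proved that three classes coincide: the critical sets of nonconstant bounded analytic functions, the critical sets of Blaschke products, and the zero sets of $A^2_1$. She noted that no geometric description was known. Theorem 1 supplies one.

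**Corollary 10.** *$\Lambda$ is the critical set of a Blaschke product if and only if, uniformly over regular $\sigma$,*

$$S(\Lambda,\sigma)\le\sum_I\sigma_I|I|\log\frac{\sqrt{\sigma_I}}{|I|}+O(1).$$

The criterion can be evaluated at the critical density. LeBlanc [Le] and Bomash [Bo] gave sufficient conditions for a sequence with random arguments to be a Bergman zero set. The exact condition is as follows.

**Theorem 11.** *Let $0<r_j<1$ with $r_j\to1$, and put $N(r)=\sum_j\log^+(r/r_j)$. Let the $x_j$ be independent and uniform on $\mathbb T$. If*

$$\int_0^1e^{pN(r)}(1-r)^\alpha\,dr<\infty,$$

*then $\Lambda=(r_je^{2\pi ix_j})$ is almost surely a zero set for $A^p_\alpha$. Otherwise no sequence with these moduli is a zero set for $A^p_\alpha$.*

*Proof.* The last assertion is the classical consequence of Jensen's formula and Jensen's inequality. Suppose the integral is finite. Constants may now depend on $p,\alpha,\Gamma$ and $(r_j)$.

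Apply Lemma 8 to $s(z)=pN(|z|)$ and $\omega=(1-|z|^2)^\alpha$. Since $s$ is radial, we may replace $\Omega_I$ for $I\in\mathcal D_n$ by $\Omega_n=\min_{J\in\mathcal D_n}\Omega_J$. Put

$$v_j=\log\frac1{r_j}=2\pi y_j,\qquad M_k=\sum_{2^{-k-1}<y_j\le2^{-k}}v_j,\qquad B_n=\sum_{k<n}M_k.$$

Evaluating $s$ at height $2^{-k-2}$ gives $M_k=O(k+1)$, so $\sum v_j^2<\infty$. Thus, for $I\in\mathcal D_n$, the series of independent centred variables

$$Y_I=\sum_{y_j\le|I|}v_j\Big(1-\frac{\mathbf 1_I(x_j)}{|I|}\Big)$$

converges almost surely. Below, $n$ denotes the generation of $I$. Comparing the contributions of each point gives

$$S(\Lambda,\sigma)=\sum_I\nu_I(B_n+Y_I).\tag{12}$$

**The random part.** Let $X_j$ be the $j$-th term of $Y_I$, and put $u=pv_j/|I|$. Since $1-e^{-u}\ge u/(1+u)$,

$$\mathbb Ee^{pX_j}=e^{pv_j}\big(1-|I|(1-e^{-u})\big)\le\exp\Big(pv_j\frac u{1+u}\Big).$$

If $v_j$ is counted in $M_k$, then $u\le2\pi p\,2^{n-k}$. Hence $u/(1+u)\le\gamma^{k-n+1}$ for some $\gamma=\gamma(p)<1$. Put $V_n=\sum_{k\ge n}\gamma^{k-n+1}M_k$. By Fatou's lemma, $\mathbb Ee^{pY_I}\le e^{pV_n}$. Therefore

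$$\Xi=\sum_I\omega_Ie^{\Omega_n+pY_I-pV_n}$$

is almost surely finite. By (3) and (12), for all $\sigma$ simultaneously,

$$pS(\Lambda,\sigma)-H_\omega(\sigma)\le\log\Xi+\sum_I\nu_I(pB_n+pV_n-\Omega_n).\tag{13}$$

**The deterministic part.** Let $\sigma$ be regular. Take independent auxiliary integer variables $\xi,G\ge0$ with

$$\Pr(\xi=n)=\sum_{I\in\mathcal D_n}\nu_I,\qquad\Pr(G\ge j)=\gamma^j.$$

Then $\mathbb EB_{n+G}=B_n+V_n$. Since $\Omega$ is Lipschitz, the last sum in (13) is at most $\mathbb E(pB_{\xi+G}-\Omega_{\xi+G})+C$.

Summing (1) over $I\in\mathcal D_n$ gives $2^{-k}\Pr(\xi=k)\le\Gamma2^{-n}\Pr(\xi=n)$ for $k\ge n$. Put $t_n=\Pr(\xi+G=n)$. For $k\ge n$, splitting the following sum at $l=n$ gives

$$2^{-k}t_k=(1-\gamma)\sum_{l\le k}2^{-l}\Pr(\xi=l)\,(\gamma/2)^{k-l}\le(1+2\Gamma)\,2^{-n}t_n.$$

For $m\ge\max\xi$, put $\xi_m=\min(\xi+G,m)$. Its law is $t_0,\dots,t_{m-1},\,t_m/(1-\gamma)$. So $\sigma'_I=\Pr(\xi_m=n)$, for $I\in\mathcal D_n$, defines a fractional partition that is regular with constant $3(1+2\Gamma)/(1-\gamma)$.

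We have $S(s,\sigma')=p\,\mathbb EB_{\xi_m}$. Proposition 4 therefore gives $\mathbb E(pB_{\xi_m}-\Omega_{\xi_m})\le C$, uniformly in $m$ and $\sigma$. Let $m\to\infty$, which is justified because $B_n$ and $\Omega_n$ grow at most polynomially. It follows that (13) is almost surely bounded over all regular $\sigma$, and Theorem 2 applies. $\square$
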